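\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bT}{{\bf T}}
\newcommand{\bH}{{\bf H}}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

\title[Almost calibrated translating solitons in $\C^2$]{A classification of almost calibrated Lagrangian translating solitons in $\C^2$ with quadratic area growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost calibrated Lagrangian translating solitons in $\C^2$ with quadratic area growth and finite genus, with branch points allowed, correspond bijectively to meromorphic functions on compact Riemann surfaces with one angle for each sheet, subject to a period condition. The entropy is the degree of the function. In particular, the simply connected solitons are classified by polynomials and angles, with no constraint. We also prove a degree--genus formula, construct embedded examples of every genus, and classify the symplectic translating solitons of finite genus and entropy less than three.
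\end{abstract}
\maketitle

{\bf Mathematics Subject Classification (2020):} 53E10 (primary), 53C42, 53D12 (secondary).

\section{Introduction}

A family of immersions $F_t:\Sigma\to M$ moves by mean curvature flow if
\[
\frac{\partial F}{\partial t}=\bH ,
\]
where $\bH$ is the mean curvature vector. In a Calabi--Yau surface the flow preserves the class of symplectic surfaces and the class of almost calibrated Lagrangian surfaces. One hopes to use it to find holomorphic curves and special Lagrangians. Chen--Li (\cite{CL1,CL2}) and Wang (\cite{Wang}) proved that these flows have no Type I singularities. Their singularities must therefore be understood through Type II blow-up limits, among which translating solitons are the basic non-static models.

\begin{definition}
A surface $\Sigma$ in $\R^4=\C^2$ is a \textbf{translating soliton} if $\bH=\bT^\perp$, where $\bT=(1,0,0,0)$. A connected Lagrangian surface is \textbf{almost calibrated} if its Lagrangian angle is a real valued function with oscillation less than $\pi$.
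\end{definition}

A smooth blow-up limit of a flow of closed surfaces is properly immersed and satisfies
\begin{enumerate}
\item ${\rm Area}(\Sigma\cap B_R)\le\Lambda R^2$ for all $R\ge1$,
\item the genus of $\Sigma$ is finite.
\end{enumerate}
One would like to know all translating solitons with these two properties.

Most earlier results give additional conditions under which the soliton is flat; see Han--Li (\cite{HL}) and Neves--Tian (\cite{NT}). Han--Li--Sun--Zhou (\cite{HLSZ}) proved that a complete translating surface in $\R^4$ with finite total curvature is a plane, and Y. Han (\cite{Han}) obtained this rigidity in all dimensions and codimensions. On the other hand, Joyce--Lee--Tsui (\cite{JLT}) found non-flat almost calibrated solitons satisfying (1) and (2). These have entropy two. Lotay--Schulze--Sz\'ekelyhidi (\cite{LSS}) showed that exact almost calibrated ancient flows in $\C^2$ with entropy less than three are special Lagrangian, unions of planes or translating solitons, and they asked which solitons occur. Very recently, Yuan (\cite{Yuan}) used Floer theory to prove the uniqueness of the Joyce--Lee--Tsui solitons among exact embedded almost calibrated solitons asymptotic to two planes. His work also treats higher dimensions. Other Lagrangian translating solitons were constructed by Castro--Lerma (\cite{CaL}) and Su (\cite{Su}). As far as we know, for finite entropy at least three there was no classification result, and no connected almost calibrated example in $\C^2$.

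\vspace{.1in}

In this paper we treat arbitrary entropy, without assuming exactness or embeddedness. Write the coordinates of $\C^2$ as
\[
z_1=s-i\theta,\qquad z_2=x+iy .
\]
On a connected Lagrangian translating soliton, the Lagrangian angle is $\theta$ plus a constant. If the soliton is almost calibrated, a translation and a rotation of $z_2$ make this constant zero and give $\sup|\theta|<\frac\pi2$. We then call the soliton \emph{normalized}. We allow isolated branch points (Definition \ref{def-adm}).

Let $W=\tau+ix$ be a meromorphic function of degree $k\ge1$ on a compact Riemann surface, and let $X$ be the complement of its poles. For large $R_0$ the set $\{\tau\ge R_0\}\subset X$ consists of $k$ half-planes, which we call the \emph{sheets}. Partial derivatives on $X$ refer to the coordinates $(\tau,x)$. We can now state the main theorem.

\begin{theorem}\label{main}
Let $(X,W)$ be as above, and attach to its sheets arbitrary angles $\theta_1,\dots,\theta_k\in(-\frac\pi2,\frac\pi2)$.
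\begin{itemize}
\item[(a)] There is exactly one $\theta\in W^{1,2}_{\rm loc}(X)$ with $\sup|\theta|<\frac\pi2$ which tends to $\theta_j$ on the $j$-th sheet as $\tau\to+\infty$ and for which the form
\begin{equation}\label{e-omega}
\omega=(\tan\theta+\partial_\tau\tan\theta)\,dx-\partial_x\theta\,d\tau
\end{equation}
is closed.
\item[(b)] If $\omega$ has no periods, then
\begin{equation}\label{e-rep}
F=\Big(\tau-\log\cos\theta-i\theta,\ x+i\int\omega\Big)
\end{equation}
is a proper, normalized, almost calibrated Lagrangian translating soliton satisfying (1) and (2). Its entropy is $k$. Its $j$-th sheet is exponentially asymptotic to a plane with Lagrangian angle $\theta_j$.
\item[(c)] Conversely, every proper, normalized, almost calibrated Lagrangian translating soliton satisfying (1) and (2) is given by \eqref{e-rep}. The data $(X,W,\theta_1,\dots,\theta_k)$ are unique up to isomorphism.
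\end{itemize}
\end{theorem}

This is a counterpart of Osserman's description of minimal surfaces with finite total curvature (\cite{Oss}). A local Weierstrass type formula for translating surfaces in $\R^4$, in terms of the Gauss map, was given by H. Lee (\cite{Lee}). For simply connected surfaces the period condition is empty, and we obtain a complete list.

\begin{theorem}\label{thm-disc}
Up to translation in $y$, the simply connected solitons of entropy $k$ in Theorem \ref{main} correspond bijectively to pairs consisting of a monic polynomial $W(\zeta)$ of degree $k$ without $\zeta^{k-1}$ term and a point $(\theta_1,\dots,\theta_k)\in(-\frac\pi2,\frac\pi2)^k$, modulo $\zeta\mapsto e^{2\pi i/k}\zeta$. Here $\theta_j$ is attached to the direction $\arg\zeta=2\pi j/k$.

If the $\theta_j$ are distinct, then the soliton is smoothly embedded if and only if the cyclic sequence $\theta_1,\dots,\theta_k$ has only one local maximum.
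\end{theorem}

The Joyce--Lee--Tsui solitons correspond to $W=\zeta^2$. For every $k\ge3$ we get new properly embedded, exact solitons diffeomorphic to $\R^2$. They depend on $3k-1$ real parameters, four of which come from rigid motions.

The next theorem controls the topology in general. Let $\sigma$ be the permutation of the sheets given by the monodromy of $W$ along a large circle, and put
\[
\inv(\sigma)=\#\big\{i<j\ \big|\ (\theta_i-\theta_j)(\theta_{\sigma(i)}-\theta_{\sigma(j)})<0\big\}.
\]
Let $b$ be the number of critical points of $W$ in $X$, counted with multiplicity. If $X$ is connected, with genus $g$ and $N$ ends, then $b=2g+N+k-2$. We call $F$ \emph{simple} if no two disjoint nonempty open sets have the same image. A simple $F$ has a double point number $\delta\ge0$, which vanishes exactly when $F$ is an embedding (Proposition \ref{prop-adj}).

\begin{theorem}\label{thm-genus}
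If the soliton $F$ in Theorem \ref{main} is simple, then $b+2\delta\le\frac{k(k-1)}2$. If the $\theta_j$ are distinct, then $F$ is simple and
\[
b+2\delta=\inv(\sigma).
\]
\end{theorem}

We do not describe all solutions of the period condition, but we solve it in every genus.

\begin{theorem}\label{thm-ex}
Let $k\ge2$, let $-\frac\pi2<\theta_1<\dots<\theta_k<\frac\pi2$, and let $\sigma$ be an involution with $\sigma(1)=k$. Then there is a connected, properly embedded soliton as in Theorem \ref{main} with these angles and this monodromy.

In particular, the inequality in Theorem \ref{thm-genus} is sharp for every $k$. For all $g\ge0$ and $N\ge g+1$ there are non-flat embedded examples with genus $g$, $N$ ends, and arbitrarily small oscillation of the Lagrangian angle.
\end{theorem}

All these surfaces are symplectic for the K\"ahler form ${\rm Re}(dz_1\wedge dz_2)$, with K\"ahler angle $\alpha$ given by $\cos\alpha=\cos\theta$. Thus (1), (2) and $\cos\alpha\ge1-\varepsilon$ allow every genus. For small entropy the symplectic case reduces to the Lagrangian one.

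\begin{theorem}\label{thm-symp}
Let $\Sigma$ be a connected, properly immersed translating soliton in $\R^4$ with finite genus and entropy less than three. If $\inf_\Sigma\cos\alpha>0$ for some compatible complex structure, then $\Sigma$ is a plane or is congruent to a Joyce--Lee--Tsui soliton.
\end{theorem}

\begin{remark}
For exact embedded Lagrangians asymptotic to two planes, the conclusion of Theorem \ref{thm-symp} is due to Yuan (\cite{Yuan}), who needs no assumption on the genus. Our proof is independent of his.
\end{remark}

The proof of Theorem \ref{main} starts from the observation that $W=s+\log\cos\theta+ix$, the projection along grim reaper cylinders, is a quasiregular map on the soliton. Quadratic area growth forces it to be a finite branched covering. On this covering, the soliton equation becomes the single equation $\eta_{\tau\tau}+\eta_\tau+(\arctan\eta)_{xx}=0$ for $\eta=\tan\theta$. This is an elliptic regularization of the equation for the slope under curve shortening flow, and it keeps the $L^1$ contraction property of that equation.

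Section 2 contains preliminaries. In Section 3 we study the covering and the equation for $\eta$. Theorem \ref{main} is proved in Section 4, Theorems \ref{thm-disc} and \ref{thm-genus} in Section 5, and Theorem \ref{thm-symp} in Section 6. The examples are constructed in Section 7.

\section{Preliminaries}

Let $*$ be the Hodge star of a Riemann surface $\Sigma$, so that $*du=dv$ in a holomorphic coordinate $u+iv$. An immersion $F=(z_1,z_2)$ is conformal and Lagrangian with angle $\vartheta$ exactly when $(F_u,F_v)$ is a positive multiple of a unitary matrix with determinant $e^{i\vartheta}$. This means $dz_2=e^{i\vartheta}*d\bar z_1$. In this case $\bH=J\nabla\vartheta$ and $\bT^\perp=J\nabla\theta$. So $F$ is a translating soliton if and only if $\vartheta-\theta$ is locally constant (\cite{JLT,NT}). This leads to the following definition.

\begin{definition}\label{def-adm}
Let $\Sigma$ be a Riemann surface with finitely many components. An \textbf{admissible soliton} is a smooth proper map $F=(s-i\theta,x+iy):\Sigma\to\C^2$, non-constant on each component, which satisfies (1), (2) and
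\begin{equation}\label{e-first}
d(x+iy)=e^{i\theta}*d(s+i\theta),\qquad \sup|\theta|<\frac\pi2 .
\end{equation}
Area is counted with multiplicity.
\end{definition}

The solitons of Theorem \ref{main} are the connected admissible solitons. We prove Theorems \ref{main} and \ref{thm-genus} for disconnected surfaces as well, with $W$ non-constant on each component.

A solution of \eqref{e-first} is weakly conformal, with area form $d\mu=ds\wedge*ds+d\theta\wedge*d\theta$. Differentiating \eqref{e-first}, and noting that $e^s*dz_2=-d(e^{s+i\theta})$, we get
\begin{equation}\label{e-second}
d(e^s*d\theta)=0,\qquad d(e^s*dz_2)=0,\qquad d(e^s*ds)=e^sd\mu .
\end{equation}
Thus $F$ is a branched minimal immersion for the metric $e^s|dz|^2$, and $\bH=\bT^\perp$ away from isolated branch points. Put
\[
\tau=s+\log\cos\theta,\qquad W=\tau+ix,\qquad \eta=\tan\theta .
\]
Taking real and imaginary parts, we see that the equation in \eqref{e-first} is equivalent to
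\begin{equation}\label{e-system}
dx=\cos\theta*d\tau,\qquad dy=\eta\,dx+\sec\theta*d\theta .
\end{equation}

The \emph{entropy} is the supremum of $(4\pi r)^{-1}\int e^{-|F-p|^2/4r}d\mu$ over $p\in\R^4$ and $r>0$. For $t>0$ and $r\ge0$ let
\[
d\nu_t=\frac1{4\pi(r+t)}\exp\Big(-\frac{|F-p-t\bT|^2}{4(r+t)}\Big)d\mu,\qquad \Delta_s=\Delta+\langle\nabla s,\nabla\,\cdot\,\rangle .
\]
On any proper translating soliton satisfying (1), Huisken's monotonicity formula (\cite{Hui}) gives
\begin{equation}\label{e-mono}
\frac d{dt}\int f\,d\nu_t=\int\Big(\Delta_sf+f\Big|\bH+\frac{(F-p-t\bT)^\perp}{2(r+t)}\Big|^2\Big)d\nu_t
\end{equation}
in the integrated sense, for bounded $f\ge0$ with $\Delta_sf\ge0$.

Equation \eqref{e-first} also says that $F$ is holomorphic for the almost complex structure
\[
I(v_1,v_2)=e^{i\theta}(-\bar v_2,\bar v_1)
\]
on $\C^2$. This is the two dimensional form of the fact that Lagrangian translating solitons are special Lagrangian for a weighted volume form (\cite{Su}). The structure $I$ is invariant under translations in $s$, $x$ and $y$. We need positivity of intersections and the relative adjunction formula.

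\begin{proposition}[\cite{McD,MW}; see also \cite{Wendl}]\label{prop-adj}
In an almost complex $4$-manifold the following hold.
\begin{itemize}
\item[(a)] Two holomorphic curves with no common open piece meet at isolated points, each with positive intersection index.
\item[(b)] The double points and branch points of a simple holomorphic curve $F$ are isolated. Each has a positive integer weight, equal to $1$ for a transverse double point, such that the sum $\delta(F)$ of the weights has the following property. Suppose that the domain $S$ is compact, that $\partial S$ contains no double or branch point, and that $V$ is a vector field along $\partial S$ nowhere tangent to $F$. Then the intersection number of $F$ with its push-off along $V$ is
\[
2\delta(F)+c_1-\chi(S).
\]
Here $c_1$ is the Chern number of the pulled back tangent bundle, relative to the frame on $\partial S$ formed by the tangent of $\partial S$ and $V$.
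\end{itemize}
\end{proposition}

Finally we recall some properties of the Joyce--Lee--Tsui solitons (\cite[Corollary I]{JLT}, \cite[Section 5]{HLSZ}). They are properly embedded copies of $\R^2$ with quadratic area growth and nowhere vanishing $\bH$. The oscillation of the Lagrangian angle can be any number in $(0,\pi)$. The set $\{s>L\}$ has two components for large $L$.

\section{The equation for the Lagrangian angle}

\subsection{The branched covering}

\begin{proposition}\label{prop-cover}
Let $F$ be an admissible soliton. There is a second complex structure $X$ on $\Sigma$, quasiconformal to the given one, such that $X$ is a compact Riemann surface with finitely many points removed, and $W$ is a meromorphic function whose poles are these points. Moreover $dy=\omega$, where $\omega$ is given by \eqref{e-omega}.
\end{proposition}

\begin{proof}
Suppose that $W$ is constant on a component. By \eqref{e-system}, $\theta+iy$ is then a proper non-constant quasiregular map from that component to $\C$. It is open and closed, hence onto. This is impossible because $\theta$ is bounded.

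By \eqref{e-system}, $W$ is $K$-quasiregular with $K=\sup\sec\theta$. The Sto\"ilow factorization (\cite[Chapter 5]{AIM}) gives a complex structure $X$ for which $W$ is holomorphic. Since $d(\cos\theta*d\tau)=0$, the zeros of $dW$ on $\Sigma$ are isolated and $W$ has local degree at least two there (\cite{HW}). So they are the critical points of $W$ on $X$. Elsewhere $(\tau,x)$ are smooth coordinates, with
\begin{equation}\label{e-star}
*d\tau=\sec\theta\,dx,\qquad *dx=-\cos\theta\,d\tau .
\end{equation}
Substituting this in \eqref{e-system} gives $dy=\omega$.

We next bound the number of preimages by the capacity argument for quasiregular maps (cf. \cite{Rick}). Suppose that a disc $D_r(w_0)$ has $m$ disjoint univalent lifts, all contained in $\{|F|<R_1\}$ with $R_1\ge1$. Let $\psi$ be $\log(R/|F|)/\log(R/R_1)$, truncated to take values in $[0,1]$. By (1),
\begin{equation}\label{e-cutoff}
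\int|\nabla\psi|^2d\mu\le\frac{3\Lambda}{\log R}\quad\text{for large }R.
\end{equation}
The function $h(w)=\big(\sum_{W(P)=w}\psi(P)^2\big)^{1/2}$ is locally Lipschitz outside a finite set. It is at least $\sqrt m$ on $D_r(w_0)$ and vanishes outside $D_{2R}(w_0)$. Applying the Cauchy--Schwarz inequality first along rays from $w_0$, and then to the sum, we obtain
\[
\frac{2\pi m}{\log(2R/r)}\le\int_\C|\nabla h|^2\le\int_X(\psi_\tau^2+\psi_x^2)\,d\tau dx\le\frac{3K\Lambda}{\log R}.
\]
Letting $R\to\infty$ gives $m\le K\Lambda$.

Now we prove that $W$ is proper. Let $\chi\in C_c^\infty(\C)$, regarded as a function on $\Sigma$ through $W$. The bound on $m$ shows that $\int(\chi^2|\nabla\tau|^2+|\nabla\chi|^2)d\mu<\infty$. On the support of $\chi$ the weight $e^s$ lies between two positive constants. Testing $d(e^s*d\theta)=0$ with $\chi^2\psi^2\theta$ gives
\[
\int\chi^2\psi^2|\nabla\theta|^2d\mu\le C\int|\nabla(\chi\psi)|^2d\mu .
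\]
By \eqref{e-cutoff} the right side stays bounded as $R\to\infty$. Since $1=|\nabla s|^2+|\nabla\theta|^2\le C(|\nabla\tau|^2+|\nabla\theta|^2)$, the preimage under $W$ of a bounded set has finite area. On the other hand $|\bH|\le1$, so every unit ball centered on $F(\Sigma)$ contains a definite amount of area. As $W$ is a Lipschitz function of $F$, it follows that $F$ is bounded on the preimage of each bounded set. Since $F$ is proper, so is $W$.

Thus $W$ is a branched covering of some finite degree $k$. For generic $R$, the surface $\{|W|\le R\}$ has bounded genus and at most $k$ boundary curves. By the Riemann--Hurwitz formula, $W$ has finitely many critical points. So $\{|W|>R\}$ is a finite union of punctured discs for large $R$, and $W$ has a pole at each puncture.
\end{proof}

\subsection{Decay estimate}

For the rest of this section, $(X,W)$ is an arbitrary covering as in the introduction. Choose $R_0$ so that all critical values lie in $D_{R_0-1}(0)$. The set $\{\tau\ge R_0\}\cup\{|x|\ge R_0\}$ is simply connected. Its preimage therefore has $k$ components $E_1,\dots,E_k$, each containing one sheet.

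By a \emph{solution} we mean a bounded $\eta\in W^{1,2}_{\rm loc}(X)$ such that $\omega$ is weakly closed, where $\theta=\arctan\eta$. With $a(\eta)=(1+\eta^2)^{-1}$, the equation is
\begin{equation}\label{e-eta}
\eta_{\tau\tau}+\eta_\tau+\theta_{xx}=0,\quad\text{or equivalently}\quad d\big(e^\tau(\eta_\tau dx-a(\eta)\eta_xd\tau)\big)=0 .
\end{equation}
We have $0<a_0\le a\le1$ and $|a'|\le1$, where $a_0$ depends on $\sup|\eta|$. In any holomorphic coordinate on $X$, including at a critical point, the second form of \eqref{e-eta} is a uniformly elliptic divergence form equation with measurable coefficients. By the De Giorgi--Nash and Schauder theories (\cite[Chapter 8]{GT}), solutions are continuous, obey the maximum principle, and are smooth away from the critical points. On a unit disc containing no critical point, the derivatives at the center are bounded by a constant times the oscillation.

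\begin{proposition}\label{prop-decay}
For every solution there are constants $\eta_1,\dots,\eta_k$ such that
\begin{equation}\label{e-decay}
|\eta-\eta_j|+|\eta_\tau|+|\eta_x|\le Ce^{-\lambda|x|-2\lambda^2\tau}\quad\text{on }E_j,\quad\text{for all }0\le\lambda\le\tfrac12 .
\end{equation}
The constant $C$ depends only on $R_0$ and a bound for $|\eta|$.
\end{proposition}

\begin{proof}
We first work on a sheet and use a two-point maximum principle (cf. \cite{AC}). Put $\kappa=1/a_0$ and
\[
Z=e^{\kappa(\eta(\tau,x)-\eta(\tau,x'))}-1,\qquad
\mathcal M=\partial_\tau^2+\partial_\tau+a(\eta(\tau,x))\partial_x^2+a(\eta(\tau,x'))\partial_{x'}^2 .
\]
Since $\theta_{xx}=a\eta_{xx}+a'\eta_x^2$ and $\kappa a\ge|a'|$, we have $\mathcal MZ\ge0$. For $R_0\le\tau\le L$ let
\[
t=L+2-\tau,\qquad \xi=\frac{|x-x'|}{\sqrt t},\qquad G(\xi)=\int_0^\xi e^{-r^2/4a_0}dr .
\]
As $G''\le0$ and $t\ge2$, for $x\ne x'$ we have
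\[
\mathcal M(G(\xi))\le\frac{\xi^2G''+3\xi G'}{4t^2}+\frac{\xi G'}{2t}+\frac{2a_0G''}t\le\frac{\xi G'+2a_0G''}t=0 .
\]
The gradient bound gives $Z\le C\min\{1,|x-x'|\}$. Hence, with $C$ independent of $L$ and for any $\varepsilon>0$, the inequality
\[
Z\le CG(\xi)+Ce^{-\tau}+\varepsilon(x^2+x'^2+4t)
\]
holds on $\{x=x'\}$, on $\{\tau=R_0\}$, on $\{\tau=L\}$ and near infinity. The right side is a supersolution, so the inequality holds for all $R_0\le\tau\le L$. Letting $\varepsilon\to0$ and then $L\to\infty$ gives ${\rm osc}\,\eta(\tau,\cdot)\le Ce^{-\tau}$.

Take $\varphi\in C^\infty_c(\R)$ with $\varphi\ge0$ and $\int\varphi=1$. The averages $m_R(\tau)=R^{-1}\int\eta\,\varphi(x/R)dx$ satisfy $m_R''+m_R'=O(R^{-2})$. A subsequence therefore converges to $\eta_j+ce^{-\tau}$ for some constants $\eta_j$ and $c$, with $|c|\le2e^{R_0}\sup|\eta|$. It follows that
\begin{equation}\label{e-top}
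|\eta-\eta_j|\le Ce^{-\tau}\quad\text{on the $j$-th sheet.}
\end{equation}

Now consider $E_j\cap\{x\ge R_0\}$. The functions $Z_\pm=e^{\pm\kappa(\eta-\eta_j)}-1$ are subsolutions of $\partial_\tau^2+\partial_\tau+a(\eta)\partial_x^2$. The function $B=e^{-\lambda x-2\lambda^2\tau}$ is a supersolution, because $4\lambda^4-2\lambda^2+\lambda^2\le0$. On $\{x=R_0\}$ we have $Z_\pm\le C\min\{1,e^{-\tau}\}\le CB$. The maximum principle on $\{x\ge R_0,\ \tau\le L\}$ gives
\[
Z_\pm\le CB+Ce^{-L}+\varepsilon\big(x^2+2(L-\tau)\big).
\]
Let $\varepsilon\to0$ and then $L\to\infty$, and argue in the same way for $x\le-R_0$. This bounds $|\eta-\eta_j|$. The bound for the derivatives follows from the interior estimate.
\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{thm-pde}
For any $\eta_1,\dots,\eta_k\in\R$ there is exactly one solution with these limits. It takes values in $[\min\eta_j,\max\eta_j]$.
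\end{theorem}

\begin{proof}
Choose a locally Lipschitz function $\eta^0$ with values in this interval and equal to $\eta_j$ on $E_j$. Let $X_n=\{|\tau|<n,\ |x|<n\}\subset X$. Given a measurable $\tilde\eta$ with values in the same interval, solve the linear problem
\[
d\big(e^\tau(\eta_\tau dx-a(\tilde\eta)\eta_xd\tau)\big)=0,\qquad \eta-\eta^0\in W_0^{1,2}(X_n).
\]
By the maximum principle, $\eta$ again takes values in the interval. The map $\tilde\eta\mapsto\eta$ is continuous and compact in $L^2$, so Schauder's theorem gives a fixed point $\eta^n$.

The function $e^{-\tau}$ solves the linear equation. So \eqref{e-top} holds for $\eta^n$, uniformly in $n$. The barrier $B$ then gives the bound \eqref{e-decay} for $|\eta^n-\eta_j|$, also uniformly. By Caccioppoli's inequality a subsequence converges, weakly in $W^{1,2}_{\rm loc}$ and almost everywhere, to a solution with the required limits.

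Let $\eta,\eta'$ be two solutions with the same limits. The differences $u=\eta-\eta'$ and $U=\theta-\theta'$ have the same sign. Kato's inequality, applied in each variable, gives
\[
|u|_{\tau\tau}+|u|_\tau+|U|_{xx}\ge\sgn(u)(u_{\tau\tau}+u_\tau+U_{xx})=0
\]
away from the critical points. Since $|u|,|U|\in W^{1,2}_{\rm loc}$ and points have zero capacity, this inequality holds weakly on all of $X$. Let $m(\tau)$ be the integral of $|u|\,dx$ over $\{{\rm Re}\,W=\tau\}$. By \eqref{e-decay} we may integrate the inequality in $x$, and we get
\[
m''+m'\ge0,\qquad 0\le m\le Ce^{-\tau/2}\quad\text{on }\R .
\]
So $h=e^{\tau/2}m$ is bounded and satisfies $h''\ge h/4\ge0$. A bounded convex function on $\R$ is constant. Hence $h=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Part (a) is Theorem \ref{thm-pde} with $\eta_j=\tan\theta_j$. For (c), Proposition \ref{prop-cover} produces $(X,W)$ and shows that $\tan\theta$ is a solution with $\omega=dy$. Proposition \ref{prop-decay} produces the angles. The data are unique because $W$ and $\theta$ are functions of $F$, and $W$ determines the complex structure $X$.

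We prove (b). Let $\Sigma$ be the surface $X$ with the conformal structure of $d\tau^2+\sec^2\theta\,dx^2$. By the measurable Riemann mapping theorem (\cite[Chapter 5]{AIM}), this is a complex structure also at the critical points of $W$. The identity $X\to\Sigma$ is quasiconformal, so it preserves $W^{1,2}_{\rm loc}$ and weakly closed $L^2_{\rm loc}$ forms. The star operator of $\Sigma$ is given by \eqref{e-star}. The identity $d(dx)=0$ and equation \eqref{e-eta} become
\[
d(\cos\theta*d\tau)=0,\qquad d(e^\tau\sec\theta*d\theta)=0 .
\]
The functions $\tau$ and $\theta$ are locally H\"older continuous, and the coefficients are smooth positive functions of them. By Schauder estimates, $\tau$ and $\theta$ are smooth on $\Sigma$. With $y=\int\omega$ we have \eqref{e-system}. So $F$ is smooth and satisfies \eqref{e-first}.

Since $|W|\le|F|+C$ and $W$ is proper, $F$ is proper. Outside a compact set, $\eta_\tau$ and $\eta_x$ are bounded, so $d\mu\le C\,d\tau dx$. This proves (1), and (2) is clear.

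By \eqref{e-omega} and \eqref{e-decay}, $d(y-\eta_jx)=O(e^{-(\tau+|x|)/2})$ on $E_j$. Integrating in $\tau$, we find a constant $\beta_j$ with
\begin{equation}\label{e-plane}
|\theta-\theta_j|+|y-\eta_jx-\beta_j|\le Ce^{-(\tau+|x|)/2}\quad\text{on }E_j .
\end{equation}
Thus the $j$-th sheet is asymptotic to the plane $\{\theta=\theta_j,\ y=\eta_jx+\beta_j\}$.

Finally, fix $p$ and $r$ and let $t\to\infty$. Each sheet is a graph with bounded gradient, and it converges to a plane through the origin after translation by $-p-t\bT$ and scaling by $(r+t)^{-1/2}$. So its $\nu_t$-measure tends to $1$. By (1), $\nu_t(\{\tau\le R_0\})\to0$. By \eqref{e-mono} with $f=1$, $\nu_t(\Sigma)$ increases to $k$. Hence the entropy is $k$. \hfill$\square$

\section{The degree--genus formula}

The set $\{\tau<-R_0\}\subset X$ consists of $k$ half-planes, which we call the \emph{lower sheets}. The $j$-th lower sheet lies in $E_j$ for $x\ge R_0$ and in $E_{\sigma(j)}$ for $x\le-R_0$. On it we write $\eta_+=\eta_j$ and $\eta_-=\eta_{\sigma(j)}$. We first show that a lower sheet looks at large scales like a curve shortening flow coming out of a corner.

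\begin{lemma}\label{lem-wake}
There are $L_n\to\infty$ and $t_n\to t_*\in[1,2]$, with $\tau_n=-L_nt_n$ outside any prescribed null set, such that on every lower sheet:
\begin{itemize}
\item[(a)] $\int_\R|\eta_\tau(\tau_n,x)|\,dx\to0$.
\item[(b)] $L_n^{-1/2}y(\tau_n,\sqrt{L_n}\,\xi)\to Y(t_*,\xi)$ and $\eta(\tau_n,\sqrt{L_n}\,\xi)\to Y_\xi(t_*,\xi)$, uniformly in $\xi\in\R$. Here $Y$ is a smooth solution of $Y_t=(\arctan Y_\xi)_\xi$ for $t>0$, and
\[
|Y-\eta_\pm\xi|\le C\sqrt t,\qquad |Y_\xi-\eta_\pm|\le Ce^{-\xi^2/8t}\qquad\text{for }\pm\xi\ge0 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Proposition \ref{prop-decay} and Theorem \ref{thm-pde} with $k=1$, every bounded solution on $\C$ is constant. Taking limits of translates, we conclude that $\eta_\tau\to0$ uniformly as $\tau\to-\infty$.

Put $f(t,\xi)=\eta(-Lt,\sqrt L\,\xi)$ and $a=a(f)$. Then
\begin{equation}\label{e-scaled}
L^{-1}f_{tt}-f_t+(af_\xi)_\xi=0 .
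\end{equation}
By \eqref{e-decay} with $\lambda=\ell/\sqrt L$,
\begin{equation}\label{e-tail}
|f-\eta_\pm|+L^{-1}|f_t|\le Ce^{-\ell|\xi|+2\ell^2t}\quad\text{for }\pm\xi\ge0,\quad 0\le\ell\le\tfrac12\sqrt L .
\end{equation}
Fix $\chi\in C_c^\infty(0,\infty)$ and a smooth $f_0(\xi)$ equal to $\eta_\pm$ for $\pm\xi\ge1$. Multiplying \eqref{e-scaled} by $\chi(t)^2(f-f_0)$ and integrating by parts gives
\[
\iint\chi^2\big(L^{-1}f_t^2+af_\xi(f_\xi-f_0')\big)=\frac12\iint\big(L^{-1}(\chi^2)''+(\chi^2)'\big)(f-f_0)^2\le C .
\]
So $\iint(L^{-1}f_t^2+f_\xi^2)$ is bounded over compact time intervals, uniformly for large $L$. Multiplying instead by $\chi^2af_t$ gives
\[
\iint\chi^2\Big(a+\frac{a'f_t}{2L}\Big)f_t^2=\frac12\iint(\chi^2)'\big(a^2f_\xi^2-L^{-1}af_t^2\big)\le C .
\]
Since $f_t/L=-\eta_\tau\to0$ uniformly, $\iint f_t^2$ is bounded as well.

Along a sequence $L_n\to\infty$, $f-f_0$ therefore converges in $L^2(\R)$, locally uniformly in $t>0$. The limit $f^\infty$ of $f$ is a bounded weak solution of $f_t=(\arctan f)_{\xi\xi}$, hence smooth. Taking $\ell=|\xi|/4t$ in \eqref{e-tail} gives $|f^\infty-\eta_\pm|\le Ce^{-\xi^2/8t}$. So
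\[
Y=\eta_+\xi-\int_\xi^\infty(f^\infty-\eta_+)
\]
has the stated properties.

Choose $t_n\in[1,2]$ with $\tau_n$ outside the null set and with $\int(f_t^2+f_\xi^2)(t_n,\xi)\,d\xi\le C$ on all lower sheets. We may assume that $t_n\to t_*$. Then $f(t_n,\cdot)\to f^\infty(t_*,\cdot)$ uniformly and in $L^1$. Splitting the integral at $|\xi|=\log L_n$ and using \eqref{e-tail} with $\ell=1$, we get
\[
\int|\eta_\tau(\tau_n,x)|\,dx=L_n^{-1/2}\int|f_t(t_n,\xi)|\,d\xi\le CL_n^{-1/2}\big(\sqrt{\log L_n}+1\big)\to0 .
\]
This is (a). The convergence of $y$ follows by integrating $y_x=\eta+\eta_\tau$ from $x=+\infty$ and using \eqref{e-plane}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-genus}]
Consider the ordered pairs $(P,P')$ of distinct points of $X$ lying over the same regular value of $W$. They form a covering $\mathcal P$ of degree $k(k-1)$ of the set of regular values. On $\mathcal P$ put
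\[
u=\eta(P)-\eta(P'),\qquad U=\theta(P)-\theta(P'),\qquad v=y(P)-y(P').
\]
Then $U=\bar au$ with $\bar a$ smooth and positive, and
\begin{equation}\label{e-dv}
dv=(u+u_\tau)dx-U_xd\tau,\qquad u_{\tau\tau}+u_\tau+(\bar au)_{xx}=0 .
\end{equation}
If $u$ vanishes on an open set, unique continuation shows that it vanishes on a component of $\mathcal P$. Then $v$ is constant on that component, and two of the $\theta_j$ are equal. It follows that $F$ is simple when the $\theta_j$ are distinct. It also follows that $F$ and $F+c\,\partial_y$ have a common open piece for only finitely many $c$.

\vspace{.1in}

\textbf{Step 1: an intersection number.} Let $Q=[\tau_-,\tau_+]\times[-R,R]$ be a large rectangle whose boundary avoids the projections of the double points. Let $\delta_Q$ be the double point number of $F$ on $S=W^{-1}(Q)$, and let $\mathcal N_Q(c)$ be the intersection number of $F|_S$ with $F|_S+c\,\partial_y$. By Proposition \ref{prop-adj}(a), $\mathcal N_Q(c)$ is nondecreasing in $Q$ for almost every $c$.

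Regard $W$ as a map on $\{|\theta|<\frac\pi2\}\subset\C^2$. Since $dx\circ I=\cos\theta\,d\tau$, the kernel of $dW$ is an $I$-complex line bundle, trivialized by $\partial_y$. The quotient bundle is identified by $dW$ with the oriented $(\tau,x)$-plane. There the tangent of $\partial S$ turns $k$ times, after the corners are rounded. So in Proposition \ref{prop-adj}(b), with $V=\partial_y$, we have $c_1=k$. Also $\chi(S)=k-b$. Hence
\begin{equation}\label{e-adj}
\mathcal N_Q(c)=b+2\delta_Q\quad\text{for all small }c>0 .
\end{equation}

\vspace{.1in}

\textbf{Step 2: a boundary integral.} Let $\Gamma\subset\mathcal P$ be the preimage of $\partial Q$, oriented counterclockwise in the $(\tau,x)$-plane. The coordinates $(\tau,x,\theta,y)$ are positively oriented for $I$. So $\mathcal N_Q(c)$ is the winding number of $U+i(v-c)$ along $\Gamma$, provided this function has no zero on $\Gamma$.

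The set $\{u=0,\ du\ne0\}$ has measure zero, and $dv=0$ on $\{u=0,\ du=0\}$. Hence, for almost every position of each side of $Q$, the set $v(\Gamma\cap\{u=0\})$ has measure zero. We use only such rectangles. For almost every $c$ we can then count the crossings of the real axis:
\[
2\mathcal N_Q(c)=\sum_{\Gamma\cap\{v=c\}}\sgn(u)\sgn(dv).
\]
For $\rho\in C_c^\infty(0,1)$ with $\rho\ge0$ and $\int\rho=1$, the area formula gives
\begin{equation}\label{e-count}
2\int\rho(c)\,\mathcal N_Q(c)\,dc=\int_\Gamma\rho(v)\sgn(u)\,dv .
\end{equation}

\vspace{.1in}

\textbf{Step 3: the inequality.} Fix a rectangle $Q_0$, and choose $\rho$ supported where \eqref{e-adj} holds for $Q_0$. For $Q\supset Q_0$, the left side of \eqref{e-count} is at least $2(b+2\delta_{Q_0})$. Take $\tau_-=\tau_n$ from Lemma \ref{lem-wake}. Let first $R\to\infty$, then $\tau_+\to\infty$, and then $n\to\infty$.

On the sides $x=\pm R$ we have $dv=-U_xd\tau$, so their contribution tends to zero by \eqref{e-decay}. On $\tau=\tau_+$, a pair of sheets with equal angles contributes $O(e^{-\tau_+/2})$. For a pair with different angles, $u$ has a fixed sign and $\sgn(u)v$ runs from $-\infty$ to $+\infty$, so the contribution is $1$. On $\tau=\tau_n$, each pair of lower sheets contributes
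\[
-\int\rho(v)\big(|u|+\sgn(u)u_\tau\big)dx\le\sup\rho\int|u_\tau|\,dx ,
\]
and this bound tends to zero by Lemma \ref{lem-wake}(a). Therefore $2(b+2\delta_{Q_0})\le k(k-1)$. Since $Q_0$ is arbitrary, the inequality follows.

\vspace{.1in}

\textbf{Step 4: the equality.} Assume that the $\theta_j$ are distinct. For a pair of lower sheets, let $D=Y-Y'$ be the difference of the limits in Lemma \ref{lem-wake}, and let $d_\pm=\eta_\pm-\eta'_\pm\ne0$. By symmetry we may assume $d_+>0$. We have $D_t=(\bar aD_\xi)_\xi$ with a smooth coefficient $a_0\le\bar a\le1$.

Suppose that $d_-<0$, so that the pair is an inversion of $\sigma$. Then $D\ge c|\xi|-C\sqrt t$ for some $c>0$. The weak and strong maximum principles give $D>0$ for $t>0$. So $v>1$ on the whole line $\tau=\tau_n$ for large $n$, and the pair contributes $0$ to \eqref{e-count}.

Suppose that $d_->0$. Then $D_\xi>0$ for $|\xi|\ge C\sqrt t$. By Kato's inequality, $\int\max\{-D_\xi,0\}\,d\xi$ is nonincreasing in $t$. It tends to zero as $t\to0$, so $D_\xi\ge0$. The strong maximum principle gives $D_\xi>0$. So $u>0$ on the whole line $\tau=\tau_n$ for large $n$, and the pair contributes $-1$ when $R$ is large.

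Now choose $n$, then $\tau_+$, and then $R$ large. By \eqref{e-plane} we have $|v|>1$ on the sides $x=\pm R$. Each pair of sheets contributes exactly $1$ on $\tau=\tau_+$. These choices do not depend on $\rho$. So for every $\rho$ the right side of \eqref{e-count} equals
\[
k(k-1)-\big(k(k-1)-2\inv(\sigma)\big)=2\inv(\sigma).
\]
By \eqref{e-adj}, $b+2\delta_Q=\inv(\sigma)$ for arbitrarily large $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-disc}]
If $X$ is simply connected, then $X=\C$ and $W$ is a polynomial. An affine change of $\zeta$ puts it in the stated form, uniquely up to a $k$-th root of unity. Every closed form on $\C$ is exact, so the first statement follows from Theorem \ref{main}.

Here $b=k-1$ and $\sigma(j)=j+1$. For distinct angles, Theorem \ref{thm-genus} shows that $F$ is an embedding if and only if $\inv(\sigma)=k-1$. Relabel the sheets by increasing angle. A $k$-cycle has $k-1$ inversions exactly when it is a product of all the adjacent transpositions, each used once. In such a product the factor $(k-1\ k)$ can be moved to one end. Its effect is then to insert $k$ just before or just after $k-1$ in the cycle formed by the other factors. By induction, these products are exactly the cycles with one local maximum.
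\end{proof}

\begin{corollary}\label{cor-JLT}
A connected immersed admissible soliton with entropy less than three is a plane or is congruent to a Joyce--Lee--Tsui soliton.
\end{corollary}

\begin{proof}
We have $k\le2$. If the $\theta_j$ are all equal, then $\theta$ is constant by Theorem \ref{thm-pde}, and \eqref{e-rep} is a plane. Otherwise $k=2$ and $\theta_1\ne\theta_2$. Theorem \ref{thm-genus} gives $b\le1$, so $W=\zeta^2+{\rm const}$. By Theorem \ref{main}, the soliton is determined up to translation by $\{\theta_1,\theta_2\}=\{\inf\theta,\sup\theta\}$. There is a normalized Joyce--Lee--Tsui soliton with the same infimum and supremum. It has $k=2$, since $\{s>L\}$ has two components for large $L$. So the two solitons agree up to translation.
\end{proof}

\section{Proof of Theorem \ref{thm-symp}}

By Corollary \ref{cor-JLT}, it suffices to show that $\Sigma$ is an almost calibrated Lagrangian for some compatible complex structure. The first part of the argument adapts the blow-up analysis of Chen--Li (\cite{CL2}) and Neves (\cite{Neves}). The second uses a convex function on a spherical cap, in the spirit of Kendall (\cite{Ken}).

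Complete the given complex structure $J_1$ to a hyperk\"ahler triple, and let
\[
{\bf n}=(\cos\alpha_{J_1},\cos\alpha_{J_2},\cos\alpha_{J_3}):\Sigma\to S^2 .
\]
Then $\Delta_s{\bf n}=-|\nabla{\bf n}|^2{\bf n}$ and $|\bH|^2\le2|\nabla{\bf n}|^2$ (\cite{HL}, \cite[Section 2]{HLSZ}). Let $2\varepsilon=\inf\cos\alpha_{J_1}$ and $h=\cos\alpha_{J_1}-\varepsilon\in[\varepsilon,1]$. Then $\Delta_s(1/h)\ge|\nabla{\bf n}|^2$. Apply \eqref{e-mono} to $f=1/h$, with $p=0$ and $r=0$. Since $\int f\,d\nu_t$ is bounded, there are $t_i\to\infty$ such that the surfaces $\Sigma_i=t_i^{-1/2}(\Sigma-t_i\bT)$, with position vector $z$, satisfy
\begin{equation}\label{e-small}
\int_{\Sigma_i}\big(|\nabla{\bf n}|^2+|\bH|^2+|z^\perp|^2\big)e^{-|z|^2/4}d\mu\to0 .
\end{equation}
After passing to a subsequence, the measures ${\bf n}_*\nu_{t_i}$ converge to a measure $m$ on $S^2$ with mass less than three.

We claim that every point $q$ in the support of $m$ has $m(\{q\})\ge1$. Fix a small $r>0$. By \eqref{e-small} and the coarea formula, there are $r_i\in(r,2r)$ such that the boundary of $\Omega_i=\{|{\bf n}-q|<r_i\}\subset\Sigma_i$ has Gaussian weighted length tending to zero. So the first variations of the $\Omega_i$ tend to zero locally. By Allard's compactness theorem (\cite{Allard}), a subsequence converges to a stationary integral varifold with $z^\perp=0$, which is a cone. The Gaussian areas converge because the entropy is bounded. The cone is nonzero because $q$ is in the support of $m$. So its Gaussian area, which equals its density at the origin, is at least one. Letting $r\to0$ proves the claim.

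The support of $m$ thus has at most two points. Let $e\in S^2$ be orthogonal to them, and put $V=\langle{\bf n},e\rangle/h$. Then
\[
\Delta_sV=\frac\varepsilon h|\nabla{\bf n}|^2V-2\langle\nabla\log h,\nabla V\rangle .
\]
Since $|\nabla\log h|\le\varepsilon^{-1}|\nabla{\bf n}|$, for a large integer $l$ we get
\[
\Delta_sV^{2l}\ge2lV^{2l}\Big(\varepsilon|\nabla{\bf n}|^2-\frac{|\nabla\log h|^2}{2l-1}\Big)\ge0 .
\]
By \eqref{e-mono}, $\int V^{2l}d\nu_t$ is nondecreasing in $t$. It tends to zero along $t_i$, so $V\equiv0$. Hence $\Sigma$ is Lagrangian for $e_1J_1+e_2J_2+e_3J_3$. Its Lagrangian angle is the angle of ${\bf n}$ on the great circle $e^\perp$. This angle lies in an interval of length less than $\pi$, because $\cos\alpha_{J_1}\ge2\varepsilon$. \hfill$\square$

\section{Examples of every genus}

In this section we prove Theorem \ref{thm-ex}. We open the double points of a union of known solitons, as in Traizet's constructions of minimal surfaces (\cite{Tra}). Because of Theorem \ref{main}, only a finite dimensional problem has to be solved, and a degree argument is enough.

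\vspace{.1in}

\textbf{Step 1: the initial configuration.} For each transposition $(i\ j)$ of $\sigma$, take a normalized Joyce--Lee--Tsui soliton with angles $\theta_i,\theta_j$. For each fixed point $j$, take a plane with angle $\theta_j$. The planes are disjoint, and $d\theta\ne0$ on the other pieces. By Sard's theorem, after generic translations in $(s,x,y)$ the pieces meet only in transverse double points, none of which is a critical point of $W$.

Their union is an admissible soliton $F^0$, with covering $(X^0,W)$ and monodromy $\sigma$. By Theorem \ref{thm-genus}, its number $\delta_0$ of double points and its number $b_0$ of critical points satisfy $b_0+2\delta_0=\inv(\sigma)$. The same theorem, applied to two pieces at a time, shows that the piece belonging to $(1\ k)$ meets each plane once and each remaining piece twice.

Let the double points lie over $w_1^0,\dots,w^0_{\delta_0}$. Choose $r_0$ so small that the discs $D_{3r_0}(w_l^0)$ lift to disjoint discs on the two branches through these points. Denote by $\theta^\pm,\eta^\pm,y^\pm$ the functions of $F^0$ on the two lifts. Decreasing $r_0$, we may assume that
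\[
g_l=(\theta^+-\theta^-,\ y^+-y^-):\overline{D_{r_0}(w_l^0)}\to\R^2
\]
vanishes only at $w_l^0$. This zero is nondegenerate.

\vspace{.1in}

\textbf{Step 2: the period map.} Let $w=(w_l)\in\mathcal B=\prod_l\overline{D_{r_0}(w_l^0)}$, and let $\varepsilon>0$ be small. Slit both lifts of the $l$-th disc along $[w_l-i\varepsilon,w_l+i\varepsilon]$ and glue them crosswise. This gives a connected covering $X_{\varepsilon,w}$ with the same sheets and the same monodromy, and with
\begin{equation}\label{e-b}
b=b_0+2\delta_0=\inv(\sigma).
\end{equation}
Near the $l$-th neck we use the coordinate $\zeta$ defined by
\[
W-w_l=\frac{i\varepsilon}2(\zeta+\zeta^{-1}),
\]
with $|\zeta|>1$ on the $+$ branch. Let $\eta$ be the solution on $X_{\varepsilon,w}$ with limits $\tan\theta_j$, and let $\omega$ be its form \eqref{e-omega}.

Fix a base point on each piece, outside the discs. Let $\gamma_l$ be a path from the base point $o^-$ of the $-$ branch to the base point $o^+$ of the $+$ branch. We choose it to depend continuously on $w$, to cross the $l$-th neck along the ray $\arg\zeta=\frac\pi2$, and to avoid the other discs. Define
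\[
A_l=\oint_{|\zeta|=1}\omega,\qquad B_l=y^0(o^+)-y^0(o^-)-\int_{\gamma_l}\omega ,
\]
where $y^0$ is the $y$-coordinate of $F^0$. Each piece of $X^0$ is simply connected. So if all $A_l$ vanish, then $\omega$ has a primitive on each slit piece which equals $y^0$ at the base point. If all $B_l$ vanish too, these primitives agree across the necks, and $\omega$ is exact.

The estimate \eqref{e-decay} is uniform in $\varepsilon$ and $w$. Isolated points are removable for bounded solutions, since they have zero capacity. The uniqueness in Theorem \ref{thm-pde} therefore has two consequences. First, for fixed $\varepsilon$, the functions $A_l$ and $B_l$ are continuous in $w$. Second, if $\varepsilon\to0$ and $w\to w^*$, then $\eta$ converges to the solution $\eta^0$ of $F^0$, smoothly away from the critical points of $X^0$ and the limits of the slits.

\vspace{.1in}

\textbf{Step 3: the neck estimate.}

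\begin{lemma}\label{lem-neck}
Let $\varepsilon\to0$ and $w\to w^*$ along a sequence.
\begin{itemize}
\item[(a)] If $\theta^+(w_l^*)\ne\theta^-(w_l^*)$, then $A_l$ eventually has the sign of $(\theta^+-\theta^-)(w_l^*)$.
\item[(b)] If $\theta^+(w_l^*)=\theta^-(w_l^*)$, then $B_l\to(y^+-y^-)(w_l^*)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $r>0$, and let $\Omega=\{\varepsilon/r<|\zeta|<r/\varepsilon\}$. Denote its outer and inner boundary circles by $C^+$ and $C^-$, both oriented counterclockwise. All estimates below hold far enough along the sequence, with constants independent of $r$. On $C^\pm$ we have
\[
\eta=\eta^\pm(w_l^*)+O(r),\qquad |\eta_\tau|+|\eta_x|\le C,\qquad \oint_{C^\pm}|dW|\le Cr .
\]
Write $\star df=e^\tau(f_\tau dx-a(\eta)f_xd\tau)$. Then $d\star d\eta=0$ and $\omega=\eta\,dx+e^{-\tau}\star d\eta$.

Let $h$ solve $d\star dh=0$ in $\Omega$, with $h=1$ on $C^+$ and $h=0$ on $C^-$. By uniform ellipticity, $\mathcal E=\int_\Omega dh\wedge\star dh$ is comparable to $1/\log(r/\varepsilon)$. On each of $C^\pm$, the form $\star dh$ is a positive measure with mass $\mathcal E$. By Green's formula,
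\[
\oint_{C^+}\star d\eta=\oint_{C^+}\eta\star dh-\oint_{C^-}\eta\star dh=q\,\mathcal E,\qquad q=(\eta^+-\eta^-)(w_l^*)+O(r).
\]
On $\{|\zeta|=1\}$ the function $\tau$ is constant and $\oint|dx|=4\varepsilon$. Hence
\[
A_l=e^{-{\rm Re}\,w_l}q\,\mathcal E+O(\varepsilon).
\]
Since $\varepsilon=o(\mathcal E)$, we obtain (a) by taking $r$ small.

In case (b) we have $q=O(r)$. The function $f=\eta-qh$ has zero flux, so $\star df=d\Psi$ for a function $\Psi$ on $\Omega$. The map $f+i\Psi$ is quasiregular, hence open or constant. It sends each of $C^\pm$ into a closed disc of radius $Cr$. The complement of two discs is connected and unbounded, so the image of $\Omega$ lies in their union. The image is also connected. Hence ${\rm osc}_\Omega\Psi\le Cr$.

Every ray $\{\arg\zeta={\rm const}\}$ in $\Omega$ has $\int|dW|\le Cr$. By the Cauchy--Schwarz inequality, on some ray $\gamma$ we have
\[
\int_\gamma|\star dh|\le C\big(\mathcal E\log(r/\varepsilon)\big)^{1/2}\le C .
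\]
Integrating the middle term by parts, we find
\[
\int_\gamma\omega=\int_\gamma\eta\,dx+\int_\gamma e^{-\tau}d\Psi+q\int_\gamma e^{-\tau}\star dh=O(r).
\]
Since $\omega$ is closed and $\oint_{C^\pm}|\omega|\le Cr$, the same estimate holds on $\gamma_l\cap\Omega$. Outside $\Omega$, the form $\omega$ converges to $dy^0$. Thus $B_l=(y^+-y^-)(w_l^*)+O(r)$. As $r$ is arbitrary, (b) follows.
\end{proof}

\vspace{.1in}

\textbf{Step 4: conclusion.} We claim that for small $\varepsilon$ the linear homotopy between $(A_l,B_l)_l$ and $(g_l(w_l))_l$ has no zero on $\partial\mathcal B$. Otherwise there is a sequence of zeros with $\varepsilon\to0$ and $w\to w^*\in\partial\mathcal B$. For some $l$ we have $g_l(w_l^*)\ne0$. If its first component is nonzero, we get a contradiction with Lemma \ref{lem-neck}(a). If not, we get a contradiction with Lemma \ref{lem-neck}(b).

The map $(g_l)_l$ has degree $\pm1$. So for every small $\varepsilon$ there is $w\in\mathcal B$ at which all $A_l$ and $B_l$ vanish. Theorem \ref{main} gives a connected soliton with the prescribed angles and monodromy. By \eqref{e-b} and Theorem \ref{thm-genus} it has $\delta=0$, so it is embedded.

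For $\sigma(j)=k+1-j$ we get $b=\frac{k(k-1)}2$, which proves the sharpness. Finally, given $g\ge0$ and $N\ge g+1$, put $k=N+g+1$ and
\[
\sigma=(1\ k)(2\ 3)(4\ 5)\cdots(2g\ \ 2g+1).
\]
This permutation has $N$ cycles, so the soliton has $N$ ends. Also
\[
b=\inv(\sigma)=2k-3+g=2g+N+k-2,
\]
so its genus is $g$. By Theorem \ref{thm-pde}, the oscillation of its Lagrangian angle is $\theta_k-\theta_1$, which can be chosen arbitrarily small. This completes the proof of Theorem \ref{thm-ex}. \hfill$\square$

\end{document}
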